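\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\spec}{\operatorname{sp}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\cG}{\mathcal G}
\newcommand{\cR}{\mathcal R}
\newcommand{\tG}{\widetilde\Gamma}

\title{Hard-Edge Universality for Matrices with\\ Non-Linear Correlated Entries}
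\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We find the limit law of the smallest singular values of a square random matrix whose entries are non-linear, approximately local functions of independent variables. When the covariance of the entries is uniformly nondegenerate, this law is the one of the real Ginibre ensemble, up to a scale factor computed from the covariance by operator scaling. In particular, the least singular value and the condition number follow Edelman's laws. The entries may be discrete and need not be stationary. For a stationary field, the scale factor is given by two integral equations involving the spectral density. The proof rests on freezing boundary innovations, a conditional Gaussian replacement, sampling of the inverse matrix, and an equidistribution estimate for null vectors. It uses neither a local law nor Dyson Brownian motion.
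\end{abstract}

\noindent{\small\textit{Mathematics Subject Classification:} 60B20, 60G60, 46L54, 15A12.}

\section{Introduction and main results}

The study of the least singular value of a large random matrix goes back to the work of von Neumann and Goldstine on numerical inversion \cite{vNG}. It now enters the smoothed analysis of algorithms \cite{SST} and the theory of non-Hermitian spectra \cite{AK}. Write $\sigma_1\le\dots\le\sigma_n$ for singular values, and let $G_n$ be an $n\times n$ matrix of independent standard real Gaussian variables. Edelman \cite{Ed} proved that
\begin{equation}\label{edelman}
\lim_{n\to\infty}\Prob\big(\sqrt n\,\sigma_1(G_n)\le x\big)=1-e^{-x-x^2/2},\qquad x\ge0 .
\end{equation}
More generally, for fixed $k$ the vector $(\sqrt n\,\sigma_j(G_n))_{j\le k}$ converges in law to a vector $(\zeta_j)_{j\le k}$ with coordinates in $(0,\infty)$; see \cite[Theorem 1]{RR}. This is the \emph{hard edge} of the spectrum. Tao and Vu \cite{TV} showed that the limit is the same for independent entries with unit variance and a sufficiently high bounded moment. Their theorem was extended to sparse matrices in \cite{CL} and sharpened quantitatively in \cite{Wa}. The lower tail of $\sigma_1$ for iid entries is studied in \cite{RV08,SSS}.

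For correlated entries, local universality has been established in the bulk \cite{AjEK,EKS}, at soft edges \cite{AEKS} and at cusps \cite{EHR}. These results do not reach the hard edge, because the Hermitian dilation of a square matrix violates their flatness assumption. There, the limit law is known for Gaussian matrices with independent, identically distributed columns, for which exact formulas exist \cite{WG,HHN}. For independent entries with unequal variances one has a local law \cite{AEK} and lower bounds on $\sigma_1$ \cite{Co}. For generally correlated entries, Alt and Kr\"uger \cite{AK} take a stretched-exponential lower bound on $\sigma_1$ as a hypothesis, and verify it when each entry has a conditional density given the others. Polynomial lower bounds for other dependent models with continuous randomness appear in \cite{Bh}. To our knowledge, whether \eqref{edelman} survives general local correlations has remained open, even for Gaussian fields. We show that it does.

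Our starting point is a recent paper of Banna, Dabo and Merlev\`ede \cite{BDM}. They extend the spectral comparison of Brailovskaya and van Handel \cite{BvH} from independent sums to non-linear functions of an iid field. Building on Berkes, Liu and Wu \cite{BLW}, they freeze blocks of innovations, split what remains into uncorrelated parts, replace these parts by Gaussian vectors, and regroup around the frozen blocks. Their conclusion locates the spectrum of the normalized matrix with an error of about $n^{-1/6}$, whereas the hard edge lives at scale $n^{-1}$. We therefore apply their scheme to a much smaller matrix, obtained by projecting a few windows of rows on the kernel of all the other rows. By the sampling idea of \cite{TV}, such a matrix determines the hard edge.

\paragraph{The model:} Rows and columns are indexed by $\Z/n\Z$, identified with $\{1,\dots,n\}$. We write $|a-b|$ for the cyclic distance, and use the maximum of the two coordinate distances on $(\Z/n\Z)^2$. For each $n$, let $(\varepsilon_p)_{p\in(\Z/n\Z)^2}$ be independent random elements, called innovations. Let $X=(X_p)$ be an $n\times n$ matrix of centered real random variables that are functions of the innovations, and put
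\[
X_p^{(r)}=\E\big[X_p\mid \varepsilon_q:\ |q-p|\le r\big].
\]
Let $\nu=10^9$. We assume that there are $K,\lambda>0$, independent of $n$, such that
\begin{itemize}
\item[(A1)] $\|X_p\|_\nu\le K$ for all $p$;
\item[(A2)] $\|X_p-X_p^{(r)}\|_2\le K(1+r)^{-\nu}$ for all $p$ and all integers $r\ge0$;
\item[(A3)] $\Var\big(\sum_p w_pX_p\big)\ge\lambda\sum_pw_p^2$ for all real $(w_p)$.
\end{itemize}
If $|p-q|>2r$, then $|\Cov(X_p,X_q)|\le2K^2(1+r)^{-\nu}$. So the covariance matrix of the entries has norm at most some $\Lambda=\Lambda(K)$. Define
\[
S(B)=\frac1n\E[XBX^T],\qquad S^*(B)=\frac1n\E[X^TBX].
\]
Diagonalizing $B$ shows that, for every Hermitian $B\succeq0$,
\begin{equation}\label{flat}
\lambda\frac{\Tr B}n\,I\ \preceq\ S(B),\ S^*(B)\ \preceq\ \Lambda\frac{\Tr B}n\,I .
\end{equation}
There is a unique pair of real positive definite matrices $P,Q$ such that
\begin{equation}\label{scaling}
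S(Q)=P^{-1},\qquad S^*(P)=Q^{-1},\qquad \Tr Q=n,
\end{equation}
and their eigenvalues are bounded above and away from zero (Appendix \ref{app:scaling}). These are the operator scaling equations \cite{Gu}, and also the Dyson equation of \cite{AK} at the origin. We set
\[
\gamma_n=\big(n^{-1}\Tr P\big)^{1/2}.
\]

\begin{theorem}\label{thm:main}
Assume (A1)--(A3). For every fixed $k$, the vector $\big(\gamma_n\sqrt n\,\sigma_j(X)\big)_{j\le k}$ converges in law to $(\zeta_j)_{j\le k}$. In particular,
\[
\lim_{n\to\infty}\Prob\big(\gamma_n\sqrt n\,\sigma_1(X)\le x\big)=1-e^{-x-x^2/2},\qquad x\ge0 .
\]
\end{theorem}

For stationary fields the scale factor converges. Let $(\varepsilon_q)_{q\in\Z^2}$ be iid, and let $X_p=g((\varepsilon_{p+q})_{q\in\Z^2})$, $p\in\Z^2$, be real and centered. The function $g$ need not be causal. Assume (A1) and (A2), now with the maximum distance on $\Z^2$. The field then has a continuous spectral density $f$, defined by
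\[
\E X_{0,0}X_{u,v}=\int_0^1\!\!\int_0^1 f(x,y)\,e^{2\pi i(ux+vy)}\,dx\,dy .
\]

\begin{theorem}\label{thm:stat}
Suppose that $f>0$ everywhere. The equations
\begin{equation}\label{sinkhorn}
\varphi(x)=\int_0^1\frac{f(x,y)}{\psi(y)}\,dy,\qquad \psi(y)=\int_0^1\frac{f(x,y)}{\varphi(x)}\,dx,\qquad\int_0^1\frac{dy}{\psi(y)}=1
\end{equation}
have a unique positive continuous solution. The conclusion of Theorem \ref{thm:main} holds for $X=(X_{a,b})_{1\le a,b\le n}$, with $\gamma_n$ replaced by $\gamma=\big(\int_0^1dx/\varphi(x)\big)^{1/2}$.
\end{theorem}

\begin{remark}
As in \cite{TV}, the exponent $\nu$ is a large absolute constant that we have not tried to optimize. Bounded fields with exponentially decaying coupling coefficients, which are the fields of \cite{BDM}, satisfy (A1) and (A2). We do not treat complex entries, nonzero means, or spectral densities with zeros. In Example 1 below the scale factor diverges as a zero of $f$ appears.
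\end{remark}

\noindent\textbf{Example 1.} Let the $\varepsilon_{a,b}$ be independent signs and $|\alpha|<1$. For $X_{a,b}=\varepsilon_{a,b}+\alpha\varepsilon_{a-1,b}$, the density $f$ depends only on $x$, and $\gamma^2=1/(1-\alpha^2)$. For $X_{a,b}=\varepsilon_{a,b}+\alpha\varepsilon_{a-1,b-1}$, both marginals of $f$ are constant, and $\gamma^2=1/(1+\alpha^2)$. The entries have the same law in the two models, but the scales differ. For any field with uncorrelated entries of unit variance, $\gamma=1$.

\medskip
\noindent\textbf{Example 2.} Let $Z$ be a Gaussian moving average of unit variance, with exponentially decaying coefficients and positive spectral density $f_Z$. Put $X_p=\operatorname{sign}Z_p$. The Hermite expansion gives $f\ge\frac2\pi f_Z$, so Theorem \ref{thm:stat} applies to this matrix of correlated signs.

\medskip
\noindent\textbf{Example 3.} Suppose the entries are independent, satisfy (A1), and have variances $v_{ab}\ge\lambda$. Then $P$ and $Q$ are the diagonal matrices that make $(P_{aa}v_{ab}Q_{bb}/n)$ doubly stochastic. Thus Theorem \ref{thm:main} also gives the hard edge for every variance profile that is bounded above and below.

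\paragraph{Notation:} We write $\|\cdot\|$ for the Euclidean and operator norms and $\|\cdot\|_\HS$ for the Hilbert--Schmidt norm. For matrices, $O(\cdot)$ refers to the operator norm. The submatrix of $M$ formed by the rows in $W$ is $M_W$. An isometry is a real matrix with orthonormal columns. The constants $C,c>0$ depend only on $K$ and $\lambda$, and $n$ is always assumed large enough.

\section{Some intermediate results and proof strategy}\label{sec:inter}

We use the following parameters:
\begin{equation}\label{param}
m=\lfloor n^{10^{-7}}\rfloor,\qquad L=m^2,\qquad s=L^{100},\qquad \vartheta=n^{-1/100}\le s^{-500}.
\end{equation}
They are, in order, a range of dependence, the radius of a window of rows, a sample size and an error. The proof follows the chain
\[
X\ \longrightarrow\ Y\ \longrightarrow\ \tG\ \longrightarrow\ G_s .
\]
Here $Y$ has finite range, and $\tG$ is a small matrix built from $s$ windows of rows of $Y$.

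To define $Y$, clip $X_p^{(m)}$ to $[-m,m]$, subtract the mean, and add $n^{-10}U_p$. The $U_p$ are new independent variables, uniform on $[-1,1]$, and $U_p$ is counted as part of the innovation at $p$. Then $Y_p$ is centered, $|Y_p|\le3m$, and $Y_p$ depends only on the innovations within distance $m$ of $p$. The matrix $Y$ is almost surely invertible. By (A1) and (A2), $\|X_p-Y_p\|_2\le Cn^{-10}$. Hence
\begin{equation}\label{XY}
\Prob\big(\|X-Y\|>n^{-8}\big)\le Cn^{-2},
\end{equation}
and the covariance matrices of the entries of $X$ and $Y$ differ by $O(n^{-9})$. After changing $\lambda$ and $\Lambda$ by a factor $2$, the covariance bounds and \eqref{flat} hold for $Y$ as well. The corresponding maps $S_Y,S_Y^*$ differ from $S,S^*$ by $O(n^{-9}\|B\|)$. We denote the rows of $Y$ by $r_a$, and set
\[
C_{ab}=\E[r_a^Tr_b],\qquad y_i=Y^{-1}e_i,\qquad h=\|Y^{-1}\|_\HS^2 .
\]

The first estimate says that all null vectors of an almost square submatrix of $Y$ are equidistributed according to $Q$.

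\begin{proposition}\label{prop:que}
Fix a set $W$ of at most $\sqrt n$ rows and a real $n\times n$ matrix $D$ with $\|D\|\le1$. With probability at least $1-n^{-5}$, every isometry $V$ with $Y_{W^c}V=0$ satisfies
\[
\Big\|V^TDV-\frac{\Tr(QD)}n\,I\Big\|\le\vartheta .
\]
\end{proposition}

The second estimate says that no column of $Y^{-1}$ is much longer than the average.

\begin{proposition}\label{prop:deloc}
With probability at least $1-n^{-5}$, we have $\max_i\|y_i\|^2\le L^{18}(h/n+1)$.
\end{proposition}

To decorrelate a row from its neighbours we use the classical localization of the inverse of a band matrix \cite{DMS}.

\begin{lemma}\label{lem:local}
Let $\Sigma$ be real symmetric, with $cI\preceq\Sigma\preceq CI$ and $\Sigma_{ab}=0$ for $|a-b|>2m$. For each $i$ there is a vector $\omega$, supported within distance $L-4m$ of $i$, such that $\|\Sigma\omega-e_i\|\le n^{-10}$. In particular $\|\omega\|=O(1)$.
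\end{lemma}

\begin{proof}
Take $\omega=C^{-1}\sum_{0\le j<\log^2n}(I-\Sigma/C)^je_i$.
\end{proof}

Apply the lemma to $\Sigma=S_Y(Q)=P^{-1}+O(n^{-9})$, and call the resulting vectors $\omega^{(i)}$. Then
\begin{equation}\label{pi}
p_i:=\omega^{(i)}_i=P_{ii}+O(n^{-9})\in[c,C].
\end{equation}

We can now define $\tG$. Call a sample $(i_1,\dots,i_s)$ \emph{separated} if its points are at mutual distance greater than $2L$. For such a sample, let $W$ be the set of rows within distance $L$ of one of its points, and let $w=|W|=s(2L+1)\le s^2$. The kernel of $Y_{W^c}$ has dimension $w$. Let $V$ be an $n\times w$ isometry onto this kernel, chosen as a measurable function of $Y_{W^c}$. Put
\[
\Gamma=Y_WV,\qquad \tG=T\Gamma .
\]
The $W\times W$ matrix $T$ is the identity, except that its row $i_a$ is $p_{i_a}^{-1/2}(\omega^{(i_a)})^T$ for each $a\le s$. We call the rows $i_1,\dots,i_s$ \emph{central}. The matrix $T$ is block diagonal, and \eqref{pi} gives $\|T\|+\|T^{-1}\|\le C$.

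For an invertible matrix $M$ with rows indexed by $W$, let $B(M)$ be the $w\times s$ matrix with columns $M^{-1}e_{i_a}$. For $i\in W$, the vector $y_i$ lies in the kernel of $Y_{W^c}$, so $y_i=V\Gamma^{-1}e_i$. Since $Te_{i_a}=p_{i_a}^{1/2}e_{i_a}$, we obtain
\begin{equation}\label{identity}
y_{i_a}=p_{i_a}^{1/2}\,VB(\tG)e_a,\qquad \|\tG^{-1}\|^2\le C\sum_{i\in W}\|y_i\|^2 .
\end{equation}
Let $\mathcal D$ be the set of invertible $M$ with $\|M^{-1}\|\le s^3(1+\|B(M)\|)$. For a matrix $B$ with $s$ columns, let $\Theta(B)\in\R^{k+1}$ list its $k$ largest singular values and its Hilbert--Schmidt norm, all divided by $\sqrt s$. We equip $\R^{k+1}$ with the maximum norm. The central step is the following comparison.

\begin{proposition}\label{prop:comp}
Uniformly over separated samples and closed sets $F\subset\R^{k+1}$,
\[
\Prob\big(\tG\in\mathcal D,\ \Theta(B(\tG))\in F\big)\le\Prob\big(\dist(\Theta(G_s^{-1}),F)\le s^{-9}\big)+o(1).
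\]
\end{proposition}

We also need a standard Gaussian bound, recalled in Appendix \ref{app:gauss}:
\begin{equation}\label{gauss}
\Prob\big(\|G_s^{-1}\|^2_\HS>xs\big)\le Cx^{-1/2},\qquad x>0 .
\end{equation}

\paragraph{Proof of Theorem \ref{thm:main}.} We use a weighted form of the sampling argument of \cite{TV}. Draw $i_1,\dots,i_s$ independently of each other and of $Y$, with law $\pi_i=p_i/\sum_jp_j$. Since $c/n\le\pi_i\le C/n$, the sample is separated with probability $1-O(s^2L/n)$. Put
\[
A=Y^{-1}(Y^{-1})^T=\sum_iy_iy_i^T,\qquad \widehat A=\frac1s\sum_{a=1}^s\pi_{i_a}^{-1}y_{i_a}y_{i_a}^T .
\]
Given $Y$, the mean of $\widehat A$ is $A$. On the event of Proposition \ref{prop:deloc}, the conditional means of $\|\widehat A-A\|_\HS^2$ and $(\Tr\widehat A-h)^2$ are at most
\[
\frac1s\sum_i\pi_i^{-1}\|y_i\|^4\le CL^{36}s^{-1}(h+n)^2 .
\]
By Markov's inequality, with probability $1-o(1)$,
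\begin{equation}\label{sampling}
\|\widehat A-A\|+|\Tr\widehat A-h|\le s^{-1/8}(h+n).
\end{equation}
Write $B=B(\tG)$. By \eqref{pi} and \eqref{identity},
\begin{equation}\label{Ahat}
\frac{\widehat A}n=\big(\gamma_n^2+O(n^{-9})\big)\,\frac{VBB^TV^T}s .
\end{equation}
Taking traces and using \eqref{sampling}, we get
\begin{equation}\label{hbound}
h/n+1\le C\big(1+\|B\|_\HS^2/s\big)\le C(1+\|B\|^2).
\end{equation}
With \eqref{identity} and Proposition \ref{prop:deloc}, this gives $\|\tG^{-1}\|^2\le CwL^{18}(1+\|B\|^2)$. Hence $\tG\in\mathcal D$ with probability $1-o(1)$.

Proposition \ref{prop:comp} and the portmanteau theorem now show that the first $k$ coordinates of $\Theta(B)$ converge in law to $(1/\zeta_j)_{j\le k}$. Together with \eqref{gauss}, the proposition also shows that $\|B\|_\HS^2/s$ is tight. By \eqref{hbound} so is $h/n$, and \eqref{sampling} yields $\|\widehat A-A\|/n\to0$ in probability. The largest eigenvalues of $A/n$ are the numbers $1/(n\sigma_j(Y)^2)$. By \eqref{Ahat} and Weyl's inequality, $(\gamma_n\sqrt n\,\sigma_j(Y))_{j\le k}$ converges in law to $(\zeta_j)_{j\le k}$. Finally, \eqref{XY} transfers this to $X$. \qed

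\medskip
The three propositions are proved in Section \ref{sec:proofs}.

\section{Stationary fields and the condition number}

\subsection{Proof of Theorem \ref{thm:stat}}

Attach each innovation outside $\{1,\dots,n\}^2$ to the nearest point of this square. This does not increase its distance to any point of the square, so $X$ satisfies (A1) and (A2) in the cyclic setting. Condition (A3) holds with $\lambda=\min f$. It remains to prove that $\gamma_n\to\gamma$.

Let $T_n(\phi)$ be the Toeplitz matrix with entries $\int_0^1\phi(x)e^{2\pi i(a-b)x}dx$. To a real matrix $B\succeq0$ associate the positive measure on the circle
\[
\varrho_B(dy)=\frac1n\sum_{a,b}B_{ab}\,e^{2\pi i(a-b)y}\,dy .
\]
It satisfies $\int\phi\,d\varrho_B=n^{-1}\Tr(BT_n(\phi))$. By stationarity, \eqref{scaling} reads $P^{-1}=T_n(\varphi_n)$ and $Q^{-1}=T_n(\psi_n)$, where
\[
\varphi_n(x)=\int f(x,y)\,\varrho_Q(dy),\qquad\psi_n(y)=\int f(x,y)\,\varrho_P(dx).
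\]
These functions are equicontinuous and bounded above and away from zero. Consider a subsequence along which they converge uniformly to $\varphi$ and $\psi$. By Szeg\H o's theorem for products and inverses of Toeplitz matrices \cite{GS},
\[
n^{-1}\Tr\big(T_n(\psi)^{-1}T_n(\phi)\big)\to\int_0^1\phi/\psi
\]
for every continuous $\phi$. Thus $\varrho_Q\to dy/\psi$ weakly, and likewise $\varrho_P\to dx/\varphi$. So $(\varphi,\psi)$ solves \eqref{sinkhorn}, and $\gamma_n^2\to\int_0^1dx/\varphi$ along the subsequence.

For uniqueness, let $(\varphi',\psi')$ be a second solution and $\kappa=\max\psi'/\psi$. If $\psi'\ne\kappa\psi$, positivity of $f$ gives $\varphi'>\varphi/\kappa$ everywhere, and then $\psi'<\kappa\psi$ everywhere. This contradicts the definition of $\kappa$. The normalization forces $\kappa=1$. \qed

\subsection{The condition number}

\begin{corollary}
Under (A1)--(A3), for every $x>0$,
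\[
\lim_{n\to\infty}\Prob\Big(\frac{\sigma_n(X)}{\sigma_1(X)}\le x\,\gamma_n\sqrt n\;\E\|X\|\Big)=\exp\Big(-\frac1x-\frac1{2x^2}\Big).
\]
\end{corollary}

\begin{proof}
Let $u,v$ be top singular vectors of $Y$. Resampling the innovation at $p$ lowers $\|Y\|$ by at most $6m\sum_{|(a,b)-p|\le m}|u_av_b|$. The Efron--Stein inequality gives $\Var\|Y\|\le Cm^6=o(n)$, while $\E\|Y\|^2\ge\lambda n$. Since $\E\|X-Y\|\le Cn^{-9}$, it follows that $\|X\|/\E\|X\|\to1$ in probability. Now apply Theorem \ref{thm:main}.
\end{proof}

\section{Proofs of the results of Section \ref{sec:inter}}\label{sec:proofs}

We first record what freezing gives. For a set $W$ of rows, let $\cG_W$ be generated by the innovations whose row index is within distance $m$ of $W^c$. Then $Y_{W^c}$ is $\cG_W$-measurable. A row at distance greater than $2m$ from $W^c$ is independent of $\cG_W$. Moreover,
\begin{equation}\label{condcov}
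\E[r_a^Tr_b\mid\cG_W]=C_{ab}\qquad\text{for all }a,\text{ whenever }\dist(b,W^c)>4m .
\end{equation}
Indeed, if $|a-b|\le2m$, the pair $(r_a,r_b)$ is independent of $\cG_W$. Otherwise $r_b$ is centered and independent of $(r_a,\cG_W)$, and both sides vanish.

\subsection{Proof of Proposition \ref{prop:comp}}

\subsubsection{Step 1: Gaussian replacement by freezing and regrouping}

The next lemma is the triple-block construction of \cite[Section 5.1]{BDM}, written for smooth test functions. For a function $\Phi$ on a Euclidean space, let $\|D^j\Phi\|$ be the supremum of its $j$-th directional derivatives in unit directions.

\begin{lemma}\label{lem:triple}
Let $N$ be a multiple of $3$, and let $(\eta_j)_{j\in\Z/N\Z}$ be independent. Let $\xi_j=\xi_j(\eta_{j-1},\eta_j)$ be centered vectors in a Euclidean space, with $\|\xi_j\|\le\beta_j$. If $Z$ is centered Gaussian with the covariance of $\sum_j\xi_j$, then
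\[
\Big|\E\Phi\Big(\sum_j\xi_j\Big)-\E\Phi(Z)\Big|\le C\|D^3\Phi\|\sum_j\beta_j^3
\]
for every bounded $C^3$ function $\Phi$, with $C$ absolute.
\end{lemma}

\begin{proof}
Freeze the variables $\eta_{3j}$. Put
\[
\mu_j'=\E[\xi_{3j+1}\mid\eta_{3j}],\qquad \mu_j''=\E[\xi_{3j+3}\mid\eta_{3j+3}],\qquad u_j=\E[\xi_{3j+2}\mid\eta_{3j+1}].
\]
The $j$-th triple $\xi_{3j+1}+\xi_{3j+2}+\xi_{3j+3}$ equals $\mu_j'+\mu_j''+\Delta_j'+\Delta_j''$, where
\[
\Delta_j'=\xi_{3j+1}-\mu_j'+u_j,\qquad \Delta_j''=\xi_{3j+2}-u_j+\xi_{3j+3}-\mu_j'' .
\]
Given the frozen variables, the pairs $(\Delta_j',\Delta_j'')$ are independent and centered. The vector $\Delta_j'$ is then a function of $\eta_{3j+1}$, and $\Delta_j''$ has mean zero given $\eta_{3j+1}$. So the two are conditionally uncorrelated. Their conditional covariances $\Sigma_j'$ and $\Sigma_j''$ depend only on $\eta_{3j}$ and on $\eta_{3j+3}$, respectively.

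Apply Lindeberg's replacement conditionally, changing $\Delta_j'+\Delta_j''$ into $(\Sigma_j')^{1/2}g_j'+(\Sigma_j'')^{1/2}g_j''$, where $g_j',g_j''$ are independent standard Gaussian vectors. The new sum can be regrouped as
\[
\sum_j\Big(\mu_j'+(\Sigma_j')^{1/2}g_j'+\mu_{j-1}''+(\Sigma_{j-1}'')^{1/2}g_{j-1}''\Big).
\]
Its $j$-th term is centered and is a function of $(\eta_{3j},g_j',g_{j-1}'')$, so the terms are independent. The total covariance is unchanged, because the conditional mean and covariance were preserved. A second Lindeberg replacement therefore leads to $Z$. Each replacement costs at most $C\|D^3\Phi\|\sum_j\beta_j^3$, since $\E\|g\|^3\le C(\E\|g\|^2)^{3/2}$ for a centered Gaussian vector $g$ in any dimension.
\end{proof}

\subsubsection{Step 2: The conditional covariance of $\tG$}

Fix a separated sample and condition on $\cG=\cG_W$. This fixes $V$. The $a$-th central row of $\tG$ is $\rho_aV$, where
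\[
\rho_a=p_{i_a}^{-1/2}\sum_b\omega^{(i_a)}_br_b .
\]
The other rows of $\tG$ are the $r_bV$. Each $\rho_a$ is centered and independent of $\cG$. By \eqref{condcov}, the conditional cross-covariance of $\rho_aV$ with $r_bV$ is $V^T\E[\rho_a^Tr_b]V$. Its cross-covariance with $\rho_{a'}V$ is $V^T\E[\rho_a^T\rho_{a'}]V$.

The deterministic matrices $\E[\rho_a^Tr_b]$ and $\E[\rho_a^T\rho_{a'}]$ have bounded norm. With $\Sigma=S_Y(Q)$ we have $n^{-1}\Tr(QC_{bb'})=\Sigma_{bb'}$. Lemma \ref{lem:local} then gives, for every non-central $b\in W$,
\[
\frac{\Tr\big(Q\,\E[\rho_a^Tr_b]\big)}n=O(n^{-10}),\qquad \frac{\Tr\big(Q\,\E[\rho_a^T\rho_{a'}]\big)}n=\delta_{aa'}+O(n^{-10}).
\]
Apply Proposition \ref{prop:que} to these matrices and to the $n$ matrices $e_je_j^T$. We obtain a $\cG$-measurable event of probability $1-o(1)$ on which the following hold.
\begin{itemize}
\item[(a)] The conditional covariance of an entry in a central row of $\tG$ with any other entry is $O(\vartheta)$, and its conditional variance is $1+O(\vartheta)$.
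\item[(b)] $\|V^Te_j\|^2\le2\vartheta$ for every $j$.
\end{itemize}
From now on the frozen innovations are fixed in this event.

Let $\Gamma'$ be the following Gaussian matrix. Its central rows form an $s\times w$ matrix $G$ of independent standard variables. Its other rows form a matrix $O'$ independent of $G$. We let $O'$ have the conditional mean of the non-central rows of $\tG$, and their conditional covariance plus $\vartheta I$. No bound on this mean is needed. By (a), $\tG$ and $\Gamma'$ have the same mean, and their covariance matrices differ entrywise by $O(\vartheta)$.

The matrix $\Gamma'$ has a density, so it is almost surely invertible. Let $\mathsf N$ be an isometry onto the kernel of $O'$, chosen as a function of $O'$. Then $B(\Gamma')=\mathsf N(G\mathsf N)^{-1}$, and $G\mathsf N$ has the law of $G_s$. Consequently
\begin{equation}\label{exact}
B(\Gamma')\ \text{ has the same singular values, in law, as }\ G_s^{-1}.
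\end{equation}

\subsubsection{Step 3: Comparison between $\tG$ and $\Gamma'$}

Cut the cycle of columns into $N$ arcs with lengths in $[2m,4m]$, where $N$ is a multiple of $3$. Let $\eta_j$ collect the unfrozen innovations whose column index lies in the $j$-th arc. Let $J_j$ be this arc shifted back by $m$. The columns of $Y_W$ indexed by $J_j$ depend only on $(\eta_{j-1},\eta_j)$. Hence $\tG-\E[\tG\mid\cG]=\sum_j\xi_j$, where
\[
\xi_j=T\big(Y_{W,J_j}-\E[Y_{W,J_j}\mid\cG]\big)V_{J_j},\qquad\|\xi_j\|_\HS\le\beta_j:=Cm^{3/2}w^{1/2}\|V_{J_j}\|_\HS .
\]
By (b) and $\sum_j\|V_{J_j}\|_\HS^2=w$,
\[
\sum_j\beta_j^3\le Cm^5w^{5/2}\vartheta^{1/2}\le s^{-240}.
\]

Let $\mathcal A$ be a nonempty Borel set of $w\times w$ matrices, and let $\delta=s^{-20}$. With distances in Hilbert--Schmidt norm and an independent Gaussian matrix $G_w$, put
\[
\Phi(M)=\Prob\big(\dist(M+\delta G_w,\mathcal A)\le w^2\delta\big).
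\]
Then $\Phi\ge1-w^{-2}$ on $\mathcal A$, and $\Phi\le w^{-2}$ at distance greater than $2w^2\delta$ from $\mathcal A$. Differentiating the Gaussian density gives $\|D^j\Phi\|\le C\delta^{-j}$ for $j=2,3$.

By Lemma \ref{lem:triple}, replacing $\tG$ by a Gaussian matrix with the same conditional mean and covariance changes the mean of $\Phi$ by at most $C\delta^{-3}s^{-240}$. By Gaussian interpolation, passing from that matrix to $\Gamma'$ changes it by at most $C\delta^{-2}w^4\vartheta$. Since $2w^2\delta<s^{-15}$, we get
\begin{equation}\label{prokhorov}
\Prob(\tG\in\mathcal A\mid\cG)\le\Prob\big(\dist(\Gamma',\mathcal A)<s^{-15}\big)+Cw^{-2}.
\end{equation}

\subsubsection{Step 4: Conclusion of the proof}

Take $\mathcal A=\{M\in\mathcal D:\Theta(B(M))\in F\}$; there is nothing to prove if this set is empty. Write $B'=B(\Gamma')$. By \eqref{gauss} and \eqref{exact}, $\|B'\|\le s$ with probability $1-O(s^{-1/2})$. Suppose that this holds, and that $\|M-\Gamma'\|<s^{-15}$ for some $M\in\mathcal A$. The identity $B(M)-B'=M^{-1}(\Gamma'-M)B'$ and the definition of $\mathcal D$ give
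\[
\|B(M)-B'\|\le s^{-11}\big(1+\|B(M)\|\big)\le s^{-11}\big(1+s+\|B(M)-B'\|\big).
\]
Hence $\|B(M)-B'\|\le s^{-9}$, and so $\dist(\Theta(B'),F)\le s^{-9}$. Insert this in \eqref{prokhorov}, use \eqref{exact}, and integrate over the frozen innovations. \qed

\subsection{Proof of Proposition \ref{prop:que}}

We derive the proposition from the absence of outliers for a deformed matrix. Eigenvector information is extracted from deformed spectra in a related way in \cite{BCSvH}. We use the following result.

\begin{theorem}[{\cite[Theorem 2.16]{BvH}}]\label{thm:bvh}
Let $\mathcal H=\mathcal H_0+\sum_iZ_i$ be a $d\times d$ self-adjoint matrix, where $\mathcal H_0$ is deterministic and the $Z_i$ are independent, centered and self-adjoint, with $\|Z_i\|\le R$. Let $\sigma^2=\|\sum_i\E Z_i^2\|$, and let $v^2$ be the norm of the covariance matrix of the entries of $\mathcal H$. Let $\mathcal H_{\rm free}$ be the operator-valued semicircular element with the same mean and covariance. For $u\ge0$, with probability at least $1-2de^{-u}$, the spectrum of $\mathcal H$ lies within distance
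\[
C\big((v\sigma)^{1/2}(\log d)^{3/4}+vu^{1/2}+R^{1/3}\sigma^{2/3}u^{2/3}+Ru\big)
\]
of $\spec(\mathcal H_{\rm free})$, where $C$ is universal.
\end{theorem}

Let $D$ now be complex Hermitian with $\|D\|\le1$, and put $\bar d=\Tr(QD)/n\in[-1,1]$. We show that, with probability $1-O(n^{-7})$, every complex unit vector $v$ with $Y_{W^c}v=0$ satisfies
\begin{equation}\label{goal}
v^*Dv\le\bar d+\vartheta/2 .
\end{equation}
The proposition follows by applying this to $\pm\frac12(D+D^T)$ and $\pm\frac1{2i}(D-D^T)$, for the matrix $D$ of its statement. We set
\[
b=\lfloor n^{1/20}\rfloor,\qquad\theta=m/b,\qquad t=\theta^{1/4}.
\]

\subsubsection{Step 1: Reduction to independent blocks}

Cut $\Z/n\Z$ into arcs with lengths in $[b,2b)$. Call the first $2m$ points of an arc its margin, and the remaining points its core. Let $\cR$ be the set of rows that lie in a core and not in $W$. Then $|\cR^c|\le C\theta n$. For the rows of the $g$-th arc, cut the columns by the same partition rotated by $g$. Write
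\[
n^{-1/2}Y_{\cR}=H+H',
\]
where $H$ keeps the entries in the column cores and $H'$ those in the column margins. Each of $H$ and $H'$ is a sum of independent centered blocks of norm at most $Cbm/\sqrt n$.

Every row contains at most $C\theta n$ positions of $H'$. Thanks to the rotations, so does every column: it lies in a margin for at most $Cmn/b^2$ values of $g$. The upper bound on the covariance of $Y$ then gives
\[
\|\E H'H'^T\|+\|\E H'^TH'\|\le C\theta .
\]
By the matrix Bernstein inequality \cite{Tr}, $\|H'\|^2\le C\theta\log n$ with probability at least $1-n^{-7}$. On this event, the vectors in \eqref{goal} satisfy
\begin{equation}\label{Hv}
\|Hv\|^2=\|H'v\|^2\le C\theta\log n .
\end{equation}
Put $S_H(B)=\E HBH^T$ and $S_H^*(B)=\E H^TBH$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{SH}
S_H(B)=S(B)_{\cR,\cR}+O(t^2\|B\|),\qquad S_H^*(B)=S^*(B\oplus0)+O(t^2\|B\|).
\end{equation}

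\subsubsection{Step 2: A lower bound for the free model}

Choose real matrices $A_j$ such that $H$ has the covariance of $\sum_jg_jA_j$, with $g_j$ independent standard Gaussian variables. The free model of $H$ is $x=x_++x_-$, where
\[
x_+=\sum_jA_j\otimes\ell_j,\qquad x_-=\sum_jA_j\otimes\ell_j^*,
\]
and the $\ell_j$ are creation operators on the full Fock space, so that $\ell_i^*\ell_j=\delta_{ij}$. We identify a matrix $B$ with $B\otimes1$. Then $x_+^*Bx_+=S_H^*(B)$ and $x_-Bx_-^*=S_H(B)$.

The following computation is in the spirit of Lehner \cite{Le}. Let $Z\succ0$ and $R=(t^3I+S_H(Z))^{-1}$. For a vector $\xi$, put $\eta=Rx_+\xi$. Then
\begin{align*}
t^{-3}\|x\xi\|^2&\ge2\operatorname{Re}\langle\eta,x_+\xi\rangle+2\operatorname{Re}\langle x_-^*\eta,\xi\rangle-t^3\|\eta\|^2\\
&\ge2\langle\xi,S_H^*(R)\xi\rangle-\langle\eta,(S_H(Z)+t^3I)\eta\rangle-\langle\xi,Z^{-1}\xi\rangle .
\end{align*}
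The middle term on the last line is $\langle\xi,S_H^*(R)\xi\rangle$. Therefore
\begin{equation}\label{lehner}
t^{-3}x^*x\succeq S_H^*(R)-Z^{-1}.
\end{equation}

We now choose $Z$. Define
\[
\mathcal T(B)=P^{1/2}S(Q^{1/2}BQ^{1/2})P^{1/2},\qquad\mathcal U=\mathcal T^*\mathcal T .
\]
By \eqref{scaling}, $\mathcal T$ and its adjoint are unital. So $\mathcal U$ is positive, unital and trace preserving. By \eqref{flat}, the map $B\mapsto\mathcal U(B)-c\,n^{-1}(\Tr B)I$ is positive for some $c>0$. It sends $I$ to $(1-c)I$. Hence $\mathcal U$ contracts traceless Hermitian matrices by the factor $1-c$ in operator norm. The matrix $Q^{1/2}(D-\bar dI)Q^{1/2}$ is traceless. A Neumann series thus gives a Hermitian $E$ with
\[
E-\mathcal U(E)=Q^{1/2}(D-\bar dI)Q^{1/2},\qquad\|E\|\le C .
\]
Take $Z=tQ^{1/2}(I+tE)Q^{1/2}$. Then $S(Z)=tP^{-1/2}(I+t\mathcal T(E))P^{-1/2}$, and expanding the inverses gives
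\begin{equation}\label{expand}
S^*\big(S(Z)^{-1}\big)-Z^{-1}=Q^{-1/2}\big(E-\mathcal U(E)\big)Q^{-1/2}+O(t)=D-\bar dI+O(t).
\end{equation}

It remains to compare $S_H^*(R)$ with $S^*(S(Z)^{-1})$. We have $ctI\preceq S(Z)\preceq CtI$, and \eqref{SH} gives $R^{-1}=S(Z)_{\cR,\cR}+O(t^3)$. Hence $R=(S(Z)_{\cR,\cR})^{-1}+O(t)$. By the block inversion formula, the matrix
\[
S(Z)^{-1}-(S(Z)_{\cR,\cR})^{-1}\oplus0
\]
is positive semidefinite, with rank $|\cR^c|$ and norm at most $C/t$. By \eqref{flat}, its image under $S^*$ is $O(\theta/t)$. Using \eqref{SH} once more, we find $S_H^*(R)=S^*(S(Z)^{-1})+O(t)$. Combining this with \eqref{lehner} and \eqref{expand},
\begin{equation}\label{freebound}
t^{-3}x^*x+\bar dI-D\succeq-CtI .
\end{equation}

\subsubsection{Step 3: Return to the random matrix}

We linearize as is done for extreme singular values in \cite{BBvH}. Put
\[
M=\begin{pmatrix}t^{-3/2}H\\ \big((3+\bar d)I-D\big)^{1/2}\end{pmatrix},\qquad\mathcal H=\begin{pmatrix}I&M\\M^*&0\end{pmatrix}.
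\]
The models $M_{\rm free}$ and $\mathcal H_{\rm free}$ are obtained by replacing $H$ with $x$. By the Schur complement formula, a number $z<1$ lies in $\spec(\mathcal H)$ exactly when $z(z-1)\in\spec(M^*M)$. The same holds for the free model. By \eqref{freebound}, $M_{\rm free}^*M_{\rm free}\succeq(3-Ct)I$. So $\spec(\mathcal H_{\rm free})$ avoids the interval $(-z_0,1)$, where $z_0>0$ solves $z_0(1+z_0)=3-Ct$.

Apply Theorem \ref{thm:bvh} with $u=9\log n$. Its three parameters $\sigma,v,R$ are at most $Ct^{-3/2}$ times $1$, $n^{-1/2}$ and $bmn^{-1/2}$, respectively. The error is therefore at most $n^{-1/10}\le t$. With probability $1-O(n^{-8})$, the matrix $\mathcal H$ has no eigenvalue in $(-z_0+t,0]$. It follows that $M^*M\succeq(3-C't)I$. Testing this inequality on $v$ and using \eqref{Hv},
\[
v^*Dv\le\bar d+C't+Ct^{-3}\theta\log n\le\bar d+C''t\log n .
\]
Since $t\le Cm^{1/4}n^{-1/80}$, this proves \eqref{goal}. \qed

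\subsection{Proof of Proposition \ref{prop:deloc}}

The argument adapts to dependent rows the test projections of \cite{TV,RV15}. Put $d=L^{10}$. Fix a row $j$, let $J$ be the set of rows within distance $L$ of $j$, and fix an arc $I$ of $d$ rows disjoint from $J$. Let $W=I\cup J$, condition on $\cG=\cG_W$, and write $\tilde r_a=r_a-\E[r_a\mid\cG]$.

At most $8m$ rows of $W$ have a nonzero conditional mean, and $|J|\ge8m$. So there is a $\cG$-measurable orthogonal projection $\Pi$ of rank $d$ that annihilates these means and all rows outside $W$. We prove in Appendix \ref{app:bilinear} that, for $a,b\in W$,
\begin{equation}\label{bilinear}
\Prob\Big(\big|\tilde r_a\Pi\tilde r_b^T-\E[\tilde r_a\Pi\tilde r_b^T\mid\cG]\big|>L^3\sqrt d\ \Big|\ \cG\Big)\le n^{-10}.
\end{equation}
By a union bound, with probability at least $1-n^{-5}$ none of these deviations occurs, for any choice of $j,I,a,b$. We work on this event.

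By \eqref{flat}, the matrix $\Sigma=(\Tr(\Pi C_{ab})/d)_{a,b}$ satisfies the assumptions of Lemma \ref{lem:local}. Let $\omega$ be the vector it provides for the index $j$, and put $\rho=\sum_b\omega_br_b$. Note that $\sum_b|\omega_b|\le C\sqrt L$. By \eqref{condcov} and \eqref{bilinear},
\[
r_a\Pi\rho^T=d\,\delta_{aj}+O\big(L^{7/2}\sqrt d\,\big)\quad(a\in W),\qquad\|\rho\Pi\|^2\le Cd .
\]
Let $u\in\R^n$ attain its largest absolute coordinate at $j$. Since $u^TY\Pi\rho^T=\sum_{a\in W}u_a\,r_a\Pi\rho^T$, we get
\[
d\,|u_j|\le C\sqrt d\,\|u^TY\|+CL^{7/2}\sqrt d\,\big(|J|\,|u_j|+\sqrt d\,\|u_I\|\big).
\]
As $L^{9/2}\sqrt d=o(d)$, the term with $|u_j|$ on the right can be absorbed. Thus
\begin{equation}\label{sup}
|u_j|\le\|u^TY\|+CL^{7/2}\|u_I\|.
\end{equation}

Now let $j$ maximize $\|y_j\|$, and put $u_a=\langle y_a,y_j\rangle/\|y_j\|$. Then $|u_a|\le\|y_a\|\le\|y_j\|=u_j$ and $\|u^TY\|=1$. The complement of $J$ contains at least $n/(2d)$ disjoint arcs of length $d$. One of them, $I$, satisfies $\sum_{a\in I}\|y_a\|^2\le2dh/n$. For this arc, \eqref{sup} gives $\|y_j\|^2\le2+CL^{17}h/n$. \qed

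\appendix

\section{The scaling equations}\label{app:scaling}

Put $\Psi(Q)=S^*(S(Q)^{-1})^{-1}$. By \eqref{flat}, the map $Q\mapsto n\Psi(Q)/\Tr\Psi(Q)$ is continuous on the compact convex set of real positive semidefinite matrices of trace $n$. It takes positive definite values. Brouwer's theorem gives $Q$ with $S^*(P)=\kappa Q^{-1}$ for some $\kappa>0$, where $P=S(Q)^{-1}$. Since $\Tr(QS^*(P))=\Tr(S(Q)P)=n$, we have $\kappa=1$. Then \eqref{flat} yields
\[
\Lambda^{-1}I\preceq P\preceq\lambda^{-1}I,\qquad(\lambda/\Lambda)I\preceq Q\preceq(\Lambda/\lambda)I .
\]
Let $Q'$ be another solution, and let $\kappa'$ be minimal with $Q'\preceq\kappa'Q$. If $Q'\ne\kappa'Q$, then \eqref{flat} gives $Q'=\Psi(Q')\prec\Psi(\kappa'Q)=\kappa'Q$, which contradicts minimality. Hence $Q'=\kappa'Q$, and the traces force $\kappa'=1$.

\section{Two probabilistic estimates}

\subsection{Proof of \eqref{gauss}}\label{app:gauss}

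We argue as in \cite{SST}. Let $g$ be a standard Gaussian vector independent of $G_s$. Given $G_s$, the Paley--Zygmund inequality shows that $\|G_s^{-1}g\|^2\ge\frac12\|G_s^{-1}\|_\HS^2$ with probability at least $1/12$. By rotation invariance, $\|G_s^{-1}g\|$ has the law of $\|g\|/|g_0|$, where $g_0$ is an independent standard Gaussian variable. Hence the probability in \eqref{gauss} is at most
\[
12\,\Prob\big(g_0^2\le2\|g\|^2/(xs)\big)\le Cx^{-1/2}.
\]

\subsection{Proof of \eqref{bilinear}}\label{app:bilinear}

We work conditionally on $\cG$ and group the unfrozen innovations by column. For a function $F$ of these independent groups, let $F^{(j)}$ be obtained by resampling the $j$-th group. Rio's inequality for martingales \cite{Ri}, applied to the Doob martingale of $F$, gives for $p\ge2$
\begin{equation}\label{rio}
\|F-\E F\|_p^2\le(p-1)\sum_j\|F-F^{(j)}\|_p^2 .
\end{equation}
Let $x=\tilde r_a$ and $y=\tilde r_b$. Their coordinates are centered and bounded by $6m$. Resampling the $j$-th group changes only the coordinates within distance $m$ of $j$. So \eqref{rio} gives $\|xz\|_p+\|yz\|_p\le C\sqrt p\,m^2\|z\|$ for every deterministic column vector $z$. For $F=x\Pi y^T$ we have
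\[
F-F^{(j)}=(x-x^{(j)})\Pi y^T+x^{(j)}\Pi(y-y^{(j)})^T,
\]
and therefore
\[
\|F-F^{(j)}\|_p\le C\sqrt p\,m^3\sum_{|l-j|\le m}\|\Pi e_l\| .
\]
Since $\sum_l\|\Pi e_l\|^2=d$, a second application of \eqref{rio} yields $\|F-\E F\|_p\le Cp\,m^4\sqrt d=CpL^2\sqrt d$. Markov's inequality with $p=\lceil\log n\rceil$ gives \eqref{bilinear}.

\end{document}
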